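# Bi-Lipschitz regularity of spaces with an upper curvature bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which spaces with an upper curvature bound are locally bi-Lipschitz to Euclidean space: exactly those whose iterated spaces of directions are homotopy spheres. This is the Lipschitz counterpart of the topological regularity theorem of Lytchak and Nagano, and it extends the criterion of Siebenmann and Sullivan for polyhedra. In particular, every topological 4-manifold with a metric of curvature bounded above is a Lipschitz manifold. We also obtain uniform charts and Lipschitz stability, for singular spaces in dimensions other than four and for Riemannian manifolds in all dimensions. The main tool is a cut-off between uniformly close bi-Lipschitz maps.

## 1. Introduction

Spaces with curvature bounded above in the sense of Alexandrov arise as polyhedra, as buildings and as limits of Riemannian manifolds. A basic question is when such a space is locally Euclidean. Lytchak and Nagano [LN2] answered it topologically: one needs all spaces of directions to be homotopy spheres.

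Analysis requires more than a homeomorphism, so we ask when the space is a *Lipschitz manifold*, that is, locally bi-Lipschitz to open subsets of $\mathbb R^n$. The two questions differ. The double suspension of the Poincaré homology sphere, with a polyhedral CAT(1) metric, is a topological manifold but not a Lipschitz one. Siebenmann and Sullivan [SS] showed that a polyhedron is a Lipschitz manifold exactly when all its links are homotopy spheres.

Here we prove the corresponding statement for all locally compact, geodesically complete spaces with an upper curvature bound. To our knowledge it was open in every dimension $n\ge3$, even for limits of Riemannian manifolds. The closest earlier results are the following.

- Bi-Lipschitz charts exist on an open dense set [LN1]. For surfaces see [BL].
- Limits of Riemannian manifolds with curvature bounded above and injectivity radius bounded below are topological manifolds [LN2]. Stability up to Lipschitz *homotopy* equivalence is proved in [FMY].
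- CAT(0) spaces whose volume growth is close to that of $\mathbb R^n$ are bi-Lipschitz to $\mathbb R^n$ [Na]. Topological conclusions under other hypotheses are obtained in [Na, LNS, CS].

The main difficulty is that singularities accumulate at all scales. Infinitely many local charts have to be joined, and bi-Lipschitz maps cannot be averaged. Beneš­ová and Kampschulte [BK] met the same obstacle for planar quasiconformal maps. They covered the domain by small pieces on which the problem is nearly homogeneous, and joined the local solutions by a *cut-off between uniformly close maps* that keeps the distortion under control. We follow this scheme, with cones as the homogeneous objects. In dimension $n$ the cut-off is provided by Sullivan's deformation theorem [Su, TV1]. What makes it effective here is that the required closeness does not depend on the Lipschitz constants.

Several other ingredients have precedents. Gluing nearby homeomorphisms is the basis of Perelman's stability theorem for lower curvature bounds [Ka], and a Lipschitz gluing theorem is given in [Al]. Gluing along a coloured Whitney cover comes from [TV2]. Our separation of conical scales from the remaining ones is modelled on neck decompositions such as [CN]. Lemma 3.5 is a local, singular version of Stone's theorem on polyhedra [St, DJ], and its proof imitates the non-characteristic deformation lemma of [KS].

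After some background, we state the results in Section 2 and collect geometric and topological lemmas in Section 3. The theorems are proved in Section 4. The cut-off technique used there is developed in Section 5, which is independent of Sections 3 and 4.

### 1.1. Background on upper curvature bounds

A *GCBA space* is a separable, locally compact length space that is locally CAT($\kappa$) and in which local geodesics can be extended. A ball $B(p,R)$ in it is *tiny* if $\bar B(p,10R)$ is compact and CAT($\kappa$) for some $\kappa\geq0$ with $\kappa R^2\le10^{-4}$. A set is *$N$-doubling* if every closed ball contained in it is covered by $N$ closed balls of half the radius. We write $\Sigma_x$ for the space of directions and $T_xX$ for the tangent cone. We use the following facts.

**(B1)** [LN1] Every point is the centre of a tiny ball. A tiny ball $B(p,R)$ is doubling, with a constant controlled by the largest number of $R$-separated points in $\bar B(p,10R)$. The space $\Sigma_x$ is compact, geodesically complete and CAT(1). The map $\log_x$ sends $\bar B(x,r)$ onto the $r$-ball of $T_xX$ and changes distances by $o(r)$ as $r\to0$. Points with Euclidean tangent cone are dense.

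**(B2)** [LN2, Theorem 1.1] A connected GCBA space is a topological $n$-manifold if and only if all $\Sigma_x$ are homotopy equivalent to $S^{n-1}$.

**(B3)** [LN2, §3] Pointed Gromov–Hausdorff limits of uniformly doubling CAT($\kappa$) homology $n$-manifolds are homology $n$-manifolds. In a GCBA homology $n$-manifold, each $\Sigma_x$ is a homology $(n-1)$-manifold with the homology of $S^{n-1}$.

The *iterated spaces of directions of order $1$* are the spaces $\Sigma_x$. Those of order $j+1$ are the spaces of directions of those of order $j$. If $Z$ has order $k+1$, then $\mathbb R^k\times C(Z)$ is an iterated tangent cone, where $C(Z)$ is the Euclidean cone over $Z$.

**Definition 1.1.** A GCBA space is *spherical of dimension $n$* if, for $1\le j\le n$, all its iterated spaces of directions of order $j$ are homotopy equivalent to $S^{n-j}$.

By (B2), a spherical space and its iterated spaces of directions are topological manifolds. By the Poincaré conjecture, the latter are homeomorphic to spheres.

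### 1.2. Basic notation

Distances are written $|xy|$, and $X/r$ is $X$ with its metric divided by $r$. In a cone with vertex $o$ we put $|z|=|oz|$. The *distortion* of a map $g$ is $\sup\big||g(z)g(z')|-|zz'|\big|$. An *$L$-chart* is an $L$-bi-Lipschitz embedding into $\mathbb R^n$. If $X_i\to Y$ in the Gromov–Hausdorff sense, maps from a subset of $Y$ to $X_i$ *converge to the identity* if their uniform distance from the given approximations tends to zero.

Embeddings between $n$-manifolds are open. If $g$ is an open embedding into a length space and $\bar B(u,s)$ is a compact subset of its domain, then a path leaving $g(B(u,s))$ must meet $g(\partial B(u,s))$. Hence
$$g(B(u,s))\supset B(g(u),s-\delta)\quad\text{or}\quad g(B(u,s))\supset B(g(u),s/L), \tag{1.1}$$
according as $g$ has distortion at most $\delta$ or is $L$-bi-Lipschitz.

Fix $n$ and $N$. A sequence $(X_i,p_i)$ of spherical spaces of dimension $n$ is *admissible* if there are $N$-doubling tiny balls $B(p_i,R_i)$ with $R_i\to\infty$ and $\kappa_iR_i^2\to0$. Let $\mathcal Y$ be the set of pointed, proper, $N$-doubling, spherical CAT(0) spaces of dimension $n$. A cone in $\mathcal Y$ is always pointed at its vertex, and $C_1$ denotes the closed unit ball of the cone $C$.

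For compact pointed metric spaces, write $A'\preceq A$ if there is a 1-Lipschitz surjection $A\to A'$ that preserves the distance from the base point. This relation is closed under Gromov–Hausdorff convergence. A 1-Lipschitz map of a compact space onto itself is an isometry. Therefore
$$\text{if } A\preceq A'\preceq A,\text{ then every such surjection } A\to A' \text{ is an isometry.} \tag{1.2}$$
For cones, $C'\preceq C$ means $C'_1\preceq C_1$.

A *ray map* from a cone $(C,o)$ to $(Y,y)$ is a 1-Lipschitz surjection that maps each ray from $o$ isometrically onto a ray from $y$. Thus $C'\preceq C$ if and only if there is a ray map $C\to C'$.

## 2. Main results

We begin with the characterization.

**Theorem 2.1.** *A connected GCBA space is a Lipschitz $n$-manifold if and only if it is spherical of dimension $n$.*

**Corollary 2.2.** *A topological manifold of dimension at most four, equipped with a length metric of curvature bounded above, is a Lipschitz manifold. In particular, the topological 4-manifolds without quasiconformal structure found in [DS] carry no such metric.*

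The double suspension example shows that the corollary fails in dimension five.

Next we address uniformity. Call a four-dimensional tiny ball *standard* if it has a locally bi-Lipschitz embedding into $\mathbb R^4$, with no bound on the constants. Riemannian tiny balls are standard, by normal coordinates.

**Theorem 2.3.** *For all $n,N$ there is $\delta>0$ with the following property. Let $B(p,R)$ be an $N$-doubling tiny ball in a spherical space of dimension $n$, and assume it is standard if $n=4$. Then $B(p,\delta R)$ has a $\delta^{-1}$-chart.*

**Theorem 2.4.** *For all $n,N$ there is $L$ with the following property. Let $X_i$ be compact connected spherical spaces of dimension $n$ converging to a compact space $X$. Suppose that, for some fixed $R>0$, all $R$-balls in $X_i$ are tiny and $N$-doubling, and standard if $n=4$. Then $X$ is a Lipschitz manifold, and for large $i$ there are $L$-bi-Lipschitz homeomorphisms $X\to X_i$ converging to the identity.*

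**Corollary 2.5.** *The following hold in every dimension $n$.*

1. *Closed connected Riemannian $n$-manifolds with $\sec\le1$, $\operatorname{inj}\ge\rho$ and $\operatorname{vol}\le V$ are each $L$-bi-Lipschitz to a member of a finite list, where $L$ and the list depend only on $n,\rho,V$. Their Gromov–Hausdorff limits are Lipschitz manifolds.*
2. *A Hadamard $n$-manifold with $\operatorname{vol}B(p,r)\le Ar^n$ for all $r$ is $L(n,A)$-bi-Lipschitz to $\mathbb R^n$.*

**Remark 2.6 (Dimension four).** Theorem 2.1 needs no extra assumption in dimension four. We do not know whether every four-dimensional spherical tiny ball is standard, so the assumption remains in Theorems 2.3 and 2.4. The constants come from compactness and are not effective.

## 3. Some auxiliary results

**Lemma 3.1 (Approximation; [Su], [TV1, §4]).** *If $n\neq4$, every homeomorphism between Lipschitz $n$-manifolds without boundary can be uniformly approximated by locally bi-Lipschitz homeomorphisms.*

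**Lemma 3.2 (Cones over Lipschitz spheres; cf. [SS]).** *If $\Sigma$ is a Lipschitz manifold homeomorphic to $S^{n-1}$, then $C(\Sigma)$ is bi-Lipschitz to $\mathbb R^n$.*

*Proof.* For $n\ne5$, Lemma 3.1 gives a bi-Lipschitz map $\Sigma\to S^{n-1}$, which we extend homogeneously.

For $n=5$, approximate a product homeomorphism $\Sigma\times S^1\to S^4\times S^1$ by a bi-Lipschitz one, and lift it to $\Sigma\times\mathbb R\to S^4\times\mathbb R$. In logarithmic polar coordinates this is a locally bi-Lipschitz homeomorphism of the punctured cones that commutes with a dilation. Its local constants are therefore uniform, and it extends to a bi-Lipschitz map of the cones. ∎

**Lemma 3.3 (Ray maps preserve Euclidean factors).** *Let $C=\mathbb R^k\times K$ be a cone, $Y$ a proper geodesically complete CAT(0) space, and $\psi:C\to Y$ a ray map. Then $Y=\mathbb R^k\times Y'$ and $\psi=\mathrm{id}\times\psi'$, where $\psi'$ is a ray map.*

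*Proof.* By iteration it suffices to treat $k=1$. Extend the ray $s\mapsto\psi(s,o)$, $s\ge0$, backwards to a line. Its point with parameter $-s$ is $\psi(z)$ for some $z$ with $|z|=s$ and $|z\,(s,o)|\ge2s$. This forces $z=(-s,o)$, so $s\mapsto\psi(s,o)$ is a line.

Its Busemann functions satisfy $b^++b^-\ge0$. Since $\psi$ is 1-Lipschitz, also $b^\pm(\psi(t,w))\le\mp t$. So equality holds throughout, and each curve $t\mapsto\psi(t,w)$ is a line parallel to the first. These lines cover $Y$, and the claim follows from [BH, II.2.14]. ∎

**Lemma 3.4 (Vertices).** *Write a cone $C\in\mathcal Y$ as $\mathbb R^k\times K$ with $k$ maximal. If $C$ is also a cone with vertex $o'$, then $o'$ lies on the axis $\mathbb R^k\times\{o\}$.*

*Proof.* Compose the dilation by $\frac12$ about $o'$ with the dilation by $2$ about $o$. By convexity of the metric, this isometry moves every point by at most $|oo'|$. Its displacement function is convex and bounded, hence constant by geodesic completeness. It is thus a translation of the Euclidean factor [BH, II.6.15]. It doubles the $K$-component of $o'$, so that component is $o$. ∎

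The next lemma is where sphericity enters the topology. Let $\uparrow_a^z$ be the initial direction of the geodesic $[az]$.

**Lemma 3.5 (Annular sectors).** *Let $X$ be spherical of dimension $n\ge2$ and $B=B(a,R)$. Assume that $B$ is tiny, or that $X$ is compact and CAT(1) and $R<\pi$. For open $V\subset\Sigma_a$ and $0\le s<R$ put*
$$U(V,s)=\{z\in B:\ |az|>s,\ \uparrow_a^z\in V\}.$$
*Then the direction map $U(V,s)\to V$ is bijective on $\pi_0$ and on $\pi_1$.*

*Proof.* We argue by induction on $n$.

*Step 1: the case $s=0$* (cf. [Kr]). Let $V'$ be a ball of radius less than $\pi/2$ about $\xi\in\Sigma_a$. Shrink a compact subset of $U(V',0)$ towards $a$ by a small factor $\lambda$. Then join its points by geodesics to a point at distance $\lambda$ from $a$ in direction $\xi$. As $\lambda\to0$, these geodesics converge after rescaling to geodesics in $T_aX$. The limits avoid the vertex and have directions in a compact subset of $V'$. So $U(V',0)$ is weakly contractible, as is $V'$. By McCord's theorem [Mc], $U(V,0)\to V$ is a weak homotopy equivalence.

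*Step 2: for $q\in X$, $v\in\Sigma_q$ and $0<t<\pi$, the set $\Lambda=\{\xi\in\Sigma_q:|v\xi|>t\}$ is connected and simply connected.* For $n=2$ it is an arc. For $n\ge3$, fix $t<t'<\pi$. By the lemma applied to $\Sigma_q$, the inclusion of $\{t<|v\cdot|<t'\}$ into $\{0<|v\cdot|<t'\}$ is bijective on $\pi_0$ and $\pi_1$, and both sets are connected. The second set and $\Lambda$ cover $\Sigma_q\setminus\{v\}\cong\mathbb R^{n-1}$, and they intersect in the first. The claim follows from the Mayer–Vietoris and van Kampen theorems.

Call an open set $O\subset B\setminus\{a\}$ *outward* if it contains every $z\in B$ for which $[az]$ meets $O$. Put $O_s=O\cap\{|a\cdot|>s\}$. Since $U(V,0)$ is outward, it remains to show that $O_s\to O$ is bijective on $\pi_0$ and $\pi_1$ for all outward $O$ and all $s<R$.

The *shadow* of a small ball $B(z,\delta)$ is the set of $z'\in B$ such that $[az']$ meets that ball. It is connected and outward. It contracts inside the shadow of $B(z,3\delta)$: move inwards to distance at most $|az|+\delta$ from $a$, and then contract in $B(z,3\delta)$.

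*Step 3: surjectivity.* On $\pi_0$ it follows by extending geodesics. Suppose injectivity on $\pi_0$ is known for all outward sets. Cut a loop in $O$, based in $O_s$, into arcs lying in balls $B(z,\delta)$ with $B(z,3\delta)\subset O$. Move each cutting point outwards along a geodesic into $O_s$. The two new points belonging to an arc lie in a shadow $P$, so they can be joined in $P_s$. The resulting loop is homotopic in $O$ to the given one. Thus injectivity on $\pi_0$ implies surjectivity on $\pi_1$.

*Step 4: injectivity on $\pi_j$, first for $j=0$ and then for $j=1$.* By Zorn's lemma there is a maximal outward set $O'$ with $O_s\subset O'\subset O$ such that $O_s\to O'$ is injective on $\pi_j$. Suppose $z_0\in O\setminus O'$. Put
$$h(z)=|az|-M\operatorname{dist}(z_0,[az]),$$
with $M$ so large that $\{h\ge0\}\subset O$. The set $\{h\ge h(z_0)\}\setminus O'$ lies in $\bar B(a,s)$ and is compact. Let $q$ maximize $h$ on it. Then $\{h>h(q)\}\subset O'$.

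For small $c,r>0$ consider
$$W=\{z:\ 0<|qz|<2r,\ \angle(\uparrow_q^z,\uparrow_q^a)>\pi-c\}.$$
Let $z\in W$ and $\ell=|qz|$. Triangle comparison gives $|az|\ge|aq|+(\cos c-o(1))\ell$ and $\operatorname{dist}(q,[az])\le(\sin c+o(1))\ell$ as $r\to0$. Geodesics from $a$ depend locally Lipschitz continuously on their endpoints. Hence $h(z)>h(q)$ if $c$ and then $r$ are small. So $W\subset O'$, and $W$ is connected and simply connected by Steps 1 and 2.

Let $P\subset O$ be the shadow of $B(q,\delta)$ and put $s'=|aq|+r<R$. Every point beyond $q$ on a geodesic from $a$ has $h>h(q)$. By compactness, for small $\delta$,
$$P\cap\{|a\cdot|\ge s'\}\subset O',\qquad P\cap\{|a\cdot|=s'\}\subset W.$$
Every point of $P\cap O'$ can therefore be moved radially into $W$ within $P\cap O'$. Hence $O'\to O'\cup P$ is injective on $\pi_0$.

Now let $j=1$. Since $(P\cap O')_s=P_s$, the result for $\pi_0$ shows that $P\cap O'$ is connected. By Step 3, each loop in $P\cap O'$ can be moved into $(P\cap O')_{s'}$, and then radially into $W$. It is thus trivial in $O'$. By van Kampen's theorem, $O'\to O'\cup P$ is injective on $\pi_1$.

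In both cases $q\in P\setminus O'$ contradicts maximality. ∎

**Lemma 3.6 (Limits are spherical).** *Every admissible sequence subconverges to a member of $\mathcal Y$. In particular, $\mathcal Y$ is compact.*

*Proof.* A subsequence converges to a proper, geodesically complete, $N$-doubling CAT(0) space. Let $Z$ be one of its iterated spaces of directions, of order $k+1$. By (B3), $Z$ is a homology manifold with the homology of $S^{n-k-1}$. It suffices to prove that $Z$ is simply connected when $n-k\ge3$.

By a diagonal argument, $C=\mathbb R^k\times C(Z)$ is the limit of an admissible sequence $(X_i,x_i)$. By (B1) we may assume $T_{x_i}X_i=\mathbb R^n$. The maps $\log_{x_i}$ subconverge to a ray map $C\to\mathbb R^n$. By Lemma 3.3, after a rotation it preserves the coordinate $t\in\mathbb R^k$.

The set $V=\{|t|<\frac12\}\subset S^{n-1}$ is simply connected. By Lemma 3.5 with $R=2$, so is $U_i=U(V,\frac12)\subset X_i$. Since small balls are convex, loops and discs can be transferred between $C$ and $X_i$ with errors tending to zero. A loop in $\{0\}\times Z$ lifts to $U_i$ and bounds a disc there. This disc returns to a small neighbourhood of
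$$\{z=(t,w):\ \tfrac12\le|z|\le2,\ |t|\le|z|/2\}.$$
That neighbourhood misses $\mathbb R^k\times\{o\}$, whose complement retracts onto $Z$. ∎

**Lemma 3.7 (Topological stability).** *Let $n\ge2$, $n\neq4$. If proper spherical CAT(0) spaces $(Y_j,y_j)$ of dimension $n$ converge to a spherical cone $(C,o)$, then there are topological embeddings $B(o,5)\to Y_j$ converging to the identity.*

*Proof.* Let $\hat Y_j$ be $\bar B(y_j,10)$ with its boundary sphere collapsed to a point $\infty$, with the quotient metric. Define $\hat C$ likewise. Then $\hat Y_j\to\hat C$.

The open ball $B(y_j,10)$ is a contractible manifold. For $n\ge3$ it is simply connected at infinity by Lemma 3.5. Hence it is homeomorphic to $\mathbb R^n$, by [Si] for $n\geq5$ and by [HP] and the Poincaré conjecture for $n=3$. So $\hat Y_j$ is a sphere, and likewise $\hat C$.

A small ball about $\infty$ is the complement of a compact contractible set, so it is acyclic by Alexander duality. It is simply connected by Lemma 3.5, or by planarity if $n=2$. Hence it is contractible. Thus every small $r$-ball in $\hat Y_j$ or $\hat C$ contracts in the concentric $4r$-ball.

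By [Pe], the approximations $\hat Y_j\to\hat C$ are close to $\varepsilon_j$-homotopy equivalences with $\varepsilon_j\to0$. The $\alpha$-approximation theorem says that sufficiently fine homotopy equivalences from closed $n$-manifolds to a fixed closed $n$-manifold are close to homeomorphisms. It holds by [CF] for $n\ge5$, and by [Ja] and the Poincaré conjecture for $n\le3$. ∎

## 4. Proofs of the main theorems

All statements are clear for $n=1$. We fix $n\ge2$ and assume Theorem 2.1 in lower dimensions. Applied to the unit sphere of a cone, this and Lemma 3.2 show that **every cone in $\mathcal Y$ is bi-Lipschitz to $\mathbb R^n$**.

Call $(Y,y)\in\mathcal Y$ *bad* if it is the limit of an admissible sequence in which $B(p_i,1/i)$ has no $i$-chart. Call it *good* otherwise. Diagonal arguments give two properties.

- If $(Y,y)$ is good, there is $\delta>0$ such that, along every admissible sequence converging to it, $B(p_i,\delta)$ has a $\delta^{-1}$-chart for large $i$.
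- The bad spaces form a closed, scale-invariant set. Hence $(Y,y)$ is good whenever $T_yY$ is.

For $n=4$ we also use these notions with only standard balls allowed in the sequences. We call this the *standard setting*.

The plan is to show that a $\preceq$-minimal bad cone $C$ cannot exist. At scales where a nearby space stops resembling $C$, all its points are good. There we need a parametrization by $C$, with no control on its Lipschitz constant.

**Lemma 4.1 (Filling).** *Let $C=\mathbb R^k\times K\in\mathcal Y$ be a cone, with $k$ maximal. For every $\varepsilon_1>0$ there is $\varepsilon>0$ with the following property. Let $Y\in\mathcal Y$, and let $\psi:C\to Y$ be a ray map with distortion at most $2\varepsilon$ on $B(o,1/\varepsilon)$. Let $|u|\le2$, and suppose that $U=B(\psi(u),\frac1{20})$ is a Lipschitz manifold. Then there is a bi-Lipschitz embedding $g:B(u,\frac1{50})\to U$ within distance $\varepsilon_1$ of $\psi$.*

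*If $n=4$ and $k=0$, we assume in addition that all cones with a Euclidean factor are good, and that $U$ has a locally bi-Lipschitz embedding into $\mathbb R^4$.*

*Proof.* It suffices to consider a sequence of such data with $\varepsilon\to0$, and to find $g$ for some member. The maps $\psi_j$ realize a convergence $Y_j\to C$.

*Case $n\ne4$.* Restrict the embedding of Lemma 3.7 to $B(u_j,\frac1{30})$ and apply Lemma 3.1. The resulting locally bi-Lipschitz embedding is bi-Lipschitz on compact sets.

*Case $n=4$, $k\ge1$.* By Lemma 3.3, we have $C=\mathbb R\times C'$, $Y_j=\mathbb R\times Y_j'$ and $\psi_j=\mathrm{id}\times\psi_j'$. The factors are spherical of dimension three, hence Lipschitz manifolds. Apply Lemmas 3.7 and 3.1 to them, and take the product with the identity.

*Case $n=4$, $k=0$.* Fix $\rho<\min\{\varepsilon_1/10,10^{-3}\}$. Away from $o$, all tangent cones of $C$ have a Euclidean factor. Proposition 5.2 gives bi-Lipschitz embeddings $\varphi_j$ of $\{\rho\le|z|\le3\}$ into $Y_j$ converging to the identity. If $B(u_j,\frac1{50})$ misses $\bar B(o,2\rho)$, take $g=\varphi_j$.

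Otherwise put
$$D=B(y_j,\tfrac74\rho)\cup\varphi_j(\{\rho<|z|<2\rho\}).$$
By (1.1), for large $j$ this is a relatively compact open subset of $U$ with boundary $S=\varphi_j(\{|z|=2\rho\})$. It is disjoint from $\varphi_j(\{|z|\ge2\rho\})$. Embed $U$ in $\mathbb R^4$. Then $D$ becomes the bounded complementary component of $S$, and $S$ is a sphere with a bi-Lipschitz bicollar.

Identify $C$ with $\mathbb R^4$ by the homogeneous map of Lemma 3.2. By the Lipschitz Schoenflies theorem, valid in all dimensions [LV, §7], the restriction of $\varphi_j$ to $\{|z|=2\rho\}$ extends to a bi-Lipschitz map $\bar B(o,2\rho)\to\bar D$. Use this extension on $\bar B(o,2\rho)$ and $\varphi_j$ outside. ∎

We now compare a space with its limit cone at all locations and scales.

**Construction 4.2 (Approximate exponential maps).** Let an admissible sequence $(X_i,p_i)$ converge to a cone $C=\mathbb R^k\times K$, with $k$ maximal and unit sphere $\Sigma$. Choose $S_i\to\infty$ so slowly that $S_i/R_i\to0$ and there are pointed approximations $\iota_i:B(o,2S_i)\to B(p_i,2S_i)$ with additive errors tending to zero. Put $a_i(\zeta)=\iota_i(S_i\zeta)$ for $\zeta\in\Sigma$.

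Let $e_1,\dots,e_k$ be the standard basis of $\mathbb R^k$. For $x$ at bounded distance from $p_i$, define
$$f_l(x)=|p_i\,a_i(e_l)|-|x\,a_i(e_l)|,\qquad \hat x=(f(x),o)\in C.$$
Let $E_x(\hat x+s\zeta)$ be the point of $[x\,a_i(\zeta)]$ at distance $s$ from $x$. Here adding a point of the axis means translating along $\mathbb R^k$.

Suppose $|p_ix_i|$ and $r_i>0$ are bounded. After passing to a subsequence, $(X_i/r_i,x_i)\to(Y,y)\in\mathcal Y$, and
$$u\mapsto E_{x_i}(\hat x_i+r_iu)\quad\text{converges locally uniformly to a ray map }\psi:C\to Y. \tag{4.1}$$
Indeed, the comparison angle at $x_i$ between $a_i(\zeta)$ and $a_i(\xi)$ tends uniformly to $|\zeta\xi|$. By triangle comparison the maps are asymptotically 1-Lipschitz. Moreover, any geodesic from $x_i$ extends to length $S_i$, and then ends at bounded distance from some $a_i(\zeta)$. This gives surjectivity of $\psi$.

Composing $\psi$ with $\log_y$ gives $T_yY\preceq C$. The same argument applies at every point of $Y$.

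Finally, for $\eta>0$ let $\mathcal P_i(\eta)$ be the set of pairs $(x,r)$ with $x\in B(p_i,10)$ and $0<r\le10$ such that, for some $s\le r$, the pointed Gromov–Hausdorff distance between $\bar B(x,s)/s$ and $C_1$ is less than $\eta$. Membership is preserved when $r$ increases.

**Lemma 4.3 (Conical scales).** *For every $\varepsilon>0$ there are $\eta>0$ and $i_0$ such that the following hold for $i\ge i_0$ and $(x,r),(x',r)\in\mathcal P_i(\eta)$.*

*(a) The map $E_x$ has distortion at most $\varepsilon r$ on $B(\hat x,r/\varepsilon)$.*

*(b) If $|\hat x\hat x'|\le r/\varepsilon$, then $E_x$ and $E_{x'}$ are within distance $\varepsilon r$ of each other on $B(\hat x,r/\varepsilon)$.*

*Proof.* Consider a sequence of counterexamples with $\eta\to0$ and $i\to\infty$. There are $s_i\le r_i$ with $\bar B(x_i,s_i)/s_i\to C_1$. For fixed $s\ge1$, geodesic contraction maps $\bar B(x_i,sr_i)/(sr_i)$ onto $\bar B(x_i,s_i)/s_i$, with Lipschitz constant tending to $1$. So the limit in (4.1) satisfies
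$$C_1\preceq\bar B(y,s)/s\preceq C_1.$$
By (1.2), $\psi$ is an isometry. This proves (a).

For (b), put $r_i'=\max\{r_i,|x_ix_i'|\}$ and apply (4.1) at scale $r_i'$ to both $x_i$ and $x_i'$. As above, we get isometries $\psi,\psi':C\to Y$. By Lemma 3.4, $\psi'(o)=\psi(t)$ for some $t\in\mathbb R^k$.

The geodesics from $x_i$ and $x_i'$ to $a_i(\zeta)$ converge to asymptotic rays. Asymptotic rays with a given initial point are unique, so
$$\psi'(u)=\psi(t+u).$$
The functions $(f_l-f_l(x_i))/r_i'$ subconverge to a 1-Lipschitz function. Write it as $\beta\circ\psi^{-1}$. Then $\beta(se_l)=s$ and $\beta(t+se_l)=\beta(t)+s$ for $s\ge0$. Comparing $t$ with $se_l$, and $o$ with $t+se_l$, and letting $s\to\infty$, gives $\beta(t)=t_l$. Thus
$$t=\lim\,(\hat x_i'-\hat x_i)/r_i',\qquad |t|=\lim|x_ix_i'|/r_i'. \tag{4.2}$$
Since $|\hat x_i\hat x_i'|\le r_i/\varepsilon$, the ratio $r_i'/r_i$ is bounded. The identity $\psi'(u)=\psi(t+u)$ now says that $E_{x_i}$ and $E_{x_i'}$ differ by $o(r_i)$ on $B(\hat x_i,r_i/\varepsilon)$. This is a contradiction. ∎

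**Proposition 4.4.** *Let $C\in\mathcal Y$ be a cone such that every cone $C'\in\mathcal Y$ with $C'\preceq C$ and $C'\neq C$ is good. If $n\ne4$, or if $C$ has a Euclidean factor, then $C$ is good. If $n=4$ and all cones with a Euclidean factor are good, the same implication holds for every $C$ in the standard setting.*

*Proof.* Let an admissible sequence $(X_i,p_i)$ converge to $C$. We find uniform charts on $B(p_i,\frac14)$ for large $i$.

If $k=n$, all ray maps (4.1) are isometries by Lemma 3.3. The argument for (4.2), applied at the scale $|x_ix_i'|$, then shows that $f$ is a 2-chart on $B(p_i,1)$ for large $i$. So assume $k<n$.

We choose the constants in the following order. Let $\varepsilon_0$ be given by Proposition 5.1 for $C$. Take $\varepsilon\le\varepsilon_0/(100n)$ as in Lemma 4.1 with $\varepsilon_1=\varepsilon_0/2$. Then take $\eta$ from Lemma 4.3, and write $\mathcal P=\mathcal P_i(\eta)$.

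*Step 1: a scale function.* For $z\in B(o,1)$ put
$$\sigma(z)=\inf\{r+|z\hat x|:\ (x,r)\in\mathcal P\}.$$
This function is 1-Lipschitz and positive off the axis. For large $i$ we have $(p_i,1)\in\mathcal P$, so $\sigma\le2$. If $\sigma(z)>0$, choose $x_z$ with $(x_z,2\sigma(z))\in\mathcal P$ and $|z\hat x_z|<2\sigma(z)$. Put
$$\Gamma(z)=E_{x_z}(z).$$
For two such points let $s=\max\{\sigma(z),\sigma(z'),|zz'|\}$. Lemma 4.3 with $r=2s$ gives
$$|\Gamma(z')\,E_{x_z}(z')|\le2\varepsilon s,\qquad \big||\Gamma(z)\Gamma(z')|-|zz'|\big|\le4\varepsilon s. \tag{4.3}$$
Comparing $E_{x_z}$ with $E_{p_i}$ at scale $4$ gives $\big||p_i\Gamma(z)|-|z|\big|\le4\varepsilon$. So hypothesis (i) of Proposition 5.1 holds.

*Step 2: below the scale $\sigma$, the space does not resemble $C$.* Write $\sigma=\sigma(z)$. We claim that
$$(x,\sigma/4)\notin\mathcal P\qquad\text{for all }x\in B(\Gamma(z),\sigma/10). \tag{4.4}$$
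Otherwise $(x,2\sigma)\in\mathcal P$. Since $f$ is $\sqrt n$-Lipschitz, Lemma 4.3(b) applies to $x_z$ and $x$. It shows that $E_{x_z}(\hat x)$ is within $2\varepsilon\sigma$ of $E_x(\hat x)=x$. By Lemma 4.3(a), $|z\hat x|\le\sigma/10+4\varepsilon\sigma$. Then $\sigma\le\sigma/4+|z\hat x|<\sigma$, which is impossible.

*Step 3: hypothesis (ii) of Proposition 5.1 holds for all large $i$, with one constant $L$.* Suppose not. Then there are $i_j\to\infty$ and points $z_j$ at which (ii) fails with $L=j$.

Apply (4.1) at the points $x_j=x_{z_j}$ with scales $\sigma_j=\sigma(z_j)$. We obtain a ray map $\psi:C\to Y$ with distortion at most $2\varepsilon$ on $B(o,1/\varepsilon)$. We may assume that $(z_j-\hat x_j)/\sigma_j\to u$, with $|u|\le2$.

Let $y'\in B(\psi(u),\frac1{10})$. By (4.4), the spaces $\bar B(y',s)/s$ with $s\le\frac14$ have distance at least $\eta$ from $C_1$. So $T_{y'}Y\ne C$. Since $T_{y'}Y\preceq C$, the space $(Y,y')$ is good.

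By Proposition 5.2, $U=B(\psi(u),\frac1{20})$ is a Lipschitz manifold, and along a subsequence there are uniformly bi-Lipschitz embeddings $\varphi_j:U\to X_{i_j}/\sigma_j$ converging to the identity. In the standard setting, any one of them shows that $U$ embeds into $\mathbb R^4$ by a locally bi-Lipschitz map.

Let $g$ be the map given by Lemma 4.1. It does not depend on $j$. Hence the maps
$$z\mapsto\varphi_j\big(g((z-\hat x_j)/\sigma_j)\big)$$
are uniformly bi-Lipschitz from $B(z_j,\sigma_j/100)$ into $X_{i_j}$. By (4.3), they are within $(\varepsilon_1+3\varepsilon+o(1))\sigma_j<\varepsilon_0\sigma_j$ of $\Gamma$. This is a contradiction.

Proposition 5.1 now gives the required charts. ∎

*Proof (of Theorem 2.3).* If some member of $\mathcal Y$ is bad, so is its tangent cone. The bad cones form a compact set on which $\preceq$ is a closed partial order. By Zorn's lemma, this set has a minimal element if it is not empty. For $n\ne4$ this contradicts Proposition 4.4, so all members of $\mathcal Y$ are good.

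For $n=4$, the cones with a Euclidean factor form a closed set, which is downward closed by Lemma 3.3. The same argument therefore shows that all these cones are good. A second application shows that all members of $\mathcal Y$ are good in the standard setting.

Suppose now that the theorem fails with $\delta_i\to0$, and normalize $R=1$. Multiply the metrics by $\delta_i^{-1/2}$ and keep the balls of radius $\delta_i^{-1/4}$. This is an admissible sequence, and a subsequence has a bad limit. This is a contradiction. ∎

*Proof (of Theorem 2.1).* Suppose $X$ is a Lipschitz $n$-manifold. By the Arzelà–Ascoli theorem and (1.1), each iterated tangent cone $\mathbb R^k\times C(Z)$ is bi-Lipschitz to $\mathbb R^n$. By (B3), $Z$ is a homology manifold with the homology of $S^{n-k-1}$. It remains to see that $Z$ is simply connected if $k\le n-3$. As in [SS], a generic small translate of a Lipschitz disc in $\mathbb R^n$ misses the Lipschitz image of $\mathbb R^k$, because $k+2<n$. So the complement of $\mathbb R^k\times\{o\}$, which is homotopy equivalent to $Z$, is simply connected.

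Conversely, let $X$ be spherical. For $n\ne4$ apply (B1) and Theorem 2.3.

Let $n=4$, $x\in X$ and $C=T_xX$. Let $\Gamma$ be any right inverse of $\log_x$ near $o$, and put $\sigma(z)=|z|$. By (B1), hypothesis (i) of Proposition 5.1 holds once $X$ and $C$ are rescaled by a large factor.

Hypothesis (ii) holds with one constant for all $z\ne o$ sufficiently near $o$. Otherwise take $z_j\to o$ at which it fails with $L=j$. The spaces $(X/|z_j|,x)$ converge to $C$ by means of $\log_x$, and we may assume $z_j/|z_j|\to u$. Every point of $\bar B(u,\frac1{50})$ is good, because its tangent cone has a Euclidean factor. Proposition 5.2 then gives a contradiction.

By Proposition 5.1, a ball about $x$ has a chart. ∎

*Proof (of Corollary 2.2).* Manifolds with an upper curvature bound are geodesically complete [BH, II.5.12]. By (B2), their spaces of directions are homotopy spheres. By (B3), the iterated spaces of higher order are homology manifolds of dimension at most two with the homology of spheres. They are therefore spheres, and Theorem 2.1 applies. ∎

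*Proof (of Theorem 2.4).* By Theorem 2.3, all balls of radius $\delta R$ in $X_i$ have $\delta^{-1}$-charts. Apply Proposition 5.2 with $E=X$. Every subsequence has a further subsequence with embeddings $X\to X_i$ that converge to the identity and are locally $L(n,N)$-bi-Lipschitz. Their images are open and closed. A locally $L$-bi-Lipschitz homeomorphism of length spaces is $L$-bi-Lipschitz, and the theorem follows. ∎

*Proof (of Corollary 2.5).* In case 1, balls of radius $\min\{\rho,1\}/100$ are tiny. By volume comparison and (B1), they are uniformly doubling, and the class is precompact. Theorem 2.4 gives the statement on limits. It also shows that sufficiently close members of the class are $L^2$-bi-Lipschitz to each other, so a finite net provides the list.

In case 2, the ratio $\operatorname{vol}B(x,r)/r^n$ lies between its Euclidean value and $A$ for all $x$ and $r$. So the manifold is doubling. Apply Theorem 2.3 with $R\to\infty$ and pass to a limit of the charts. The limit is a bi-Lipschitz embedding whose image is open and closed in $\mathbb R^n$. ∎

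## 5. Cut-off technique for bi-Lipschitz maps

We now prove the two gluing statements used above. In the first it is essential that $\varepsilon_0$ does not depend on $L$, because in Proposition 4.4 the constant $L$ is found only after $\varepsilon_0$ has been fixed.

**Proposition 5.1 (Gluing across scales).** *Let $C$ be a cone that is bi-Lipschitz to $\mathbb R^n$. There is $\varepsilon_0\in(0,10^{-7})$, and for each $L$ there is $L'$, with the following property.*

*Let $X$ be an $n$-manifold with a length metric, and let $\bar B(x,2)\subset X$ be compact. Let $\sigma:B(o,1)\to[0,2]$ be 1-Lipschitz, with $D=\{\sigma>0\}$ dense. Suppose that $\Gamma:D\to X$ satisfies:*

*(i) for all $z,z'\in D$,*
$$\big||\Gamma(z)\Gamma(z')|-|zz'|\big|\le\varepsilon_0\max\{\sigma(z),\sigma(z'),|zz'|\},\qquad\big||x\Gamma(z)|-|z|\big|\le\varepsilon_0;$$

*(ii) for each $z\in D\cap B(o,\frac12)$ there is an $L$-bi-Lipschitz embedding $g_z:B(z,\sigma(z)/100)\to X$ within distance $\varepsilon_0\sigma(z)$ of $\Gamma$.*

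*Then $B(x,\frac14)$ has an $L'$-chart.*

**Proposition 5.2 (Gluing at a fixed scale).** *Let $X_i\to Y$ be a pointed Gromov–Hausdorff convergence of $n$-manifolds with length metrics, in which balls of any fixed radius about the base point are eventually relatively compact. Let $E\subset Y$ be compact. Suppose that for every $z\in E$ there are $z_i\to z$ and $r_z,L_z>0$ such that $B(z_i,r_z)$ has an $L_z$-chart for large $i$.*

*Then a neighbourhood $U$ of $E$ is a Lipschitz manifold, and along a subsequence there are uniformly bi-Lipschitz embeddings $U\to X_i$ converging to the identity. If all $L_z\le L$, their local constants depend only on $n$ and $L$.*

Both rest on the following cut-off theorem. It plays the role that Proposition 5.1 of [BK] plays in the plane.

**Theorem 5.3 (Sullivan [Su]; see [TV1, §3] and [Lu]).** *Let $A\subset U\subset\mathbb R^n$, with $A$ compact and $U$ open. For every $\tau>0$ there is $\varepsilon>0$ such that every embedding $h:U\to\mathbb R^n$ with $|h-\mathrm{id}|\le\varepsilon$ agrees on $A$ with a homeomorphism $H$ of $\mathbb R^n$ satisfying $|H-\mathrm{id}|\le\tau$. If $h$ is locally $L$-bi-Lipschitz, then $H$ can be taken $L^*$-bi-Lipschitz, where $L^*$ depends only on $L,A,U$.*

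The cited sources state this as a deformation theorem. On a neighbourhood of the inclusion in the space of all embeddings, there is a continuous map $h\mapsto h'$ that fixes the inclusion. It satisfies $h'=\mathrm{id}$ on $A$ and $h'=h$ outside a fixed compact subset of $U$, and it preserves the local bi-Lipschitz property quantitatively. One takes $H=h\circ(h')^{-1}$ on $h(U)$ and $H=\mathrm{id}$ elsewhere.

We need a version for infinitely many maps. For a ball $B$, let $\lambda B$ be the concentric ball with $\lambda$ times the radius.

**Lemma 5.4 (Patching).** *Given $n,L_0,\tau$ there is $\varepsilon>0$, and given $n,L_0,L$ there is $L'$, such that the following holds. Let $E$ be a subset of a proper metric space, and let $\varrho:E\to(0,\infty)$ be $\frac1{100}$-Lipschitz. Suppose each ball $B_x=B(x,\varrho(x))$, $x\in E$, has an $L_0$-chart with open image. Let $g_x:B_x\to X$ be $L$-bi-Lipschitz open embeddings such that*
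$$g_{x'}(z)\in g_x\big(B(z,\varepsilon\varrho(x))\big)\qquad\text{for }z\in\tfrac12B_x\cap\tfrac12B_{x'}. \tag{5.1}$$
*Then there is a map $g$ on $\bigcup_{x\in E}\frac1{100}B_x$ whose restriction to each $\frac1{100}B_x$ is an $L'$-bi-Lipschitz open embedding satisfying $g(z)\in g_x(B(z,\tau\varrho(x)))$.*

The proof is given at the end of the section.

*Proof (of Proposition 5.1).* We apply Lemma 5.4 with $E=D\cap B(o,\frac12)$, $\varrho=\sigma/100$ and $\tau=10^{-4}$. The charts are restrictions of one bi-Lipschitz map $C\to\mathbb R^n$.

Each $g_z$ has distortion at most $4\varepsilon_0\sigma(z)$. On overlaps, $g_z$ and $g_{z'}$ are within $3\varepsilon_0\sigma(z)$ of each other. By (1.1), condition (5.1) holds with $\varepsilon=800\varepsilon_0$. So we can fix $\varepsilon_0$ depending only on $C$.

The resulting map $g$ is uniformly bi-Lipschitz on each ball $B(z,10^{-4}\sigma(z))$. It satisfies
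$$|g(z)\Gamma(z)|\le(10^{-6}+5\varepsilon_0)\,\sigma(z)\qquad(z\in E).$$
If $z,z'\in E$ and $|zz'|\ge10^{-4}\max\{\sigma(z),\sigma(z')\}$, this estimate and (i) give
$$\big||g(z)g(z')|-|zz'|\big|\le\tfrac12|zz'|.$$
Every other pair lies in one of the balls above. So $g$ is bi-Lipschitz on $E$, with a constant depending only on $C$ and $L$.

It extends by continuity to a bi-Lipschitz embedding of $B(o,\frac12)$. Its distortion and $|x\,g(o)|$ are both less than $10^{-2}$. By (1.1), the image contains $B(x,\frac14)$. Composing $g^{-1}$ with the map $C\to\mathbb R^n$ gives the chart. ∎

*Proof (of Proposition 5.2).* Normalize the charts $\chi_i$ near $z$ by $\chi_i(z_i)=0$. They subconverge to an $L_z$-chart $\chi$ on $B(z,r_z)$. The inclusions (1.1) pass to the limit, so $\chi$ is open. On $B(z,r_z/(2L_z^2))$ the maps $\chi_i^{-1}\circ\chi$ are defined, are $L_z^2$-bi-Lipschitz, and converge to the identity.

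Cover $E$ by finitely many such balls. Choose a constant $\varrho>0$ such that every $B(x,\varrho)$, $x\in E$, lies in one of them, and let $g_x$ be the restriction of the corresponding map. By (1.1), condition (5.1) holds with $\varepsilon\to0$ as $i\to\infty$.

Lemma 5.4, with $\tau\to0$ slowly, gives maps converging to the identity that are $L'$-bi-Lipschitz on every $B(x,\varrho/100)$. Let $U=\bigcup_{x\in E}B(x,\varrho/200)$. Points of $U$ at distance less than $\varrho/200$ lie in a common ball $B(x,\varrho/100)$. For all other pairs, the bi-Lipschitz estimate follows from the convergence. ∎

*Proof (of Lemma 5.4).* Choose a maximal family of points $x_\alpha\in E$ for which the balls $\frac1{100}B_\alpha$ are disjoint. Each $\frac1{100}B_x$ then lies in some $\frac1{20}B_\alpha$.

If $\frac14B_\alpha$ and $\frac14B_\beta$ meet, their radii differ by at most one percent. A packing count in the chart of $B_\alpha$ bounds the number of such $\beta$. We can therefore colour the indices with $M=M(n,L_0)$ colours so that the balls $\frac14B_\alpha$ of one colour are disjoint. Put
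$$\mu=\frac1{10M},\qquad\lambda_\ell=\tfrac15-\ell\mu.$$

By induction on $\ell$, we construct for each $\alpha$ of colour at most $\ell$ an $L_\ell$-bi-Lipschitz open embedding $h_\alpha:\frac14B_\alpha\to B_\alpha$. It moves points by at most $\tau_\ell\varrho_\alpha$, and
$$g_\alpha\circ h_\alpha=g_\beta\circ h_\beta\qquad\text{on }\lambda_\ell B_\alpha\cap\lambda_\ell B_\beta \tag{5.2}$$
for all $\alpha,\beta$ of colour at most $\ell$. For the first colour take $h_\alpha=\mathrm{id}$.

Let $\alpha$ have colour $\ell+1$. Let $A$ be the closure of $\lambda_{\ell+1}B_\alpha\cap\bigcup_\beta\lambda_{\ell+1}B_\beta$, where $\beta$ runs over the earlier colours. Let $W$ be the open $\frac12\mu\varrho_\alpha$-neighbourhood of $A$. For every $z\in W$, the ball $B(z,\frac14\mu\varrho_\alpha)$ lies in some $\lambda_\ell B_\beta$.

By (5.1) and (5.2), the maps $g_\alpha^{-1}\circ g_\beta\circ h_\beta$ combine to a single open map $h$ on $W$. It is locally $L^2L_\ell$-bi-Lipschitz and moves points by at most $2(\varepsilon+\tau_\ell)\varrho_\alpha$. If $\varepsilon+\tau_\ell<\mu/16$, two points with the same image lie in a common $\lambda_\ell B_\beta$. Hence $h$ is injective.

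Let $\chi$ be the chart of $B_\alpha$, divided by $\varrho_\alpha$ and normalized by $\chi(x_\alpha)=0$. Then $\chi(A)\subset B(0,L_0)$. By (1.1), $\chi(W)$ contains the $\mu/(2L_0)$-neighbourhood of $\chi(A)$. Enlarge $\chi(A)$ to a union of cubes from a sufficiently fine fixed grid, and restrict $\chi h\chi^{-1}$ to a fixed small neighbourhood of this union. Only finitely many pairs of sets arise, and they depend only on $n$ and $L_0$.

If $\varepsilon$ and $\tau_\ell$ are small enough in terms of $n,L_0,\tau_{\ell+1}$, Theorem 5.3 gives a homeomorphism $H$ such that $h_\alpha=\chi^{-1}\circ H\circ\chi$ is defined on $\frac14B_\alpha$. This map moves points by at most $\tau_{\ell+1}\varrho_\alpha$ and equals $h$ on $A$. Its bi-Lipschitz constant depends only on $n,L_0,L,L_\ell$. Since the balls of colour $\ell+1$ are disjoint, (5.2) now holds at level $\ell+1$.

Start with $\tau_M=\min\{\tau,\mu\}/20$. Choose $\tau_{M-1}\ge\dots\ge\tau_1$, each at most its successor, and finally $\varepsilon\le\tau_1$. None of these choices involves $L$, and the constants $L_\ell$ do not involve $\tau$.

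Define $g=g_\alpha\circ h_\alpha$ on $\frac1{10}B_\alpha$. This is consistent by (5.2), and the required inclusion follows from (5.1). ∎
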